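# Stable Minimal Hypersurfaces Spanning Two Convex Bodies in Parallel Hyperplanes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Let $K_0,K_1\subset\mathbf R^n$, $n\ge2$, be compact convex sets with nonempty interiors and smooth boundaries. Place them in parallel hyperplanes of $\mathbf R^{n+1}$ and set
$$
\Gamma=(\partial K_0\times\{0\})\cup(\partial K_1\times\{1\}).\tag{1.1}
$$
Let $M$ be a connected minimal hypersurface with boundary $\Gamma$ that minimizes area or, more generally, is stable. We ask whether the sections of $M$ by the intermediate hyperplanes are convex, and we prove that they are, in every dimension.

Nothing is assumed about the topology of $M$. This distinguishes the question from the one answered by Shiffman [Sh], who proved that the sections are convex when $n=2$ and $M$ is already known to be an annulus. Meeks [M] conjectured that for $n=2$ every connected minimal surface bounded by $\Gamma$ is an annulus. Meeks and White [MW] showed that $\Gamma$ bounds at most two minimal annuli. Positive genus was excluded by Schoen [Sc] and Ros [R] under symmetry or flux hypotheses, and by Traizet [Tr] when the two planes are close together.

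For $n>2$ the two-dimensional tools behind Shiffman's theorem are missing, and for $n\ge7$ an area minimizing hypersurface may have singularities [BDG]. Schoen's reflection argument still applies to symmetric boundaries, and Korevaar [K] proved convexity of the sections when $M$ is a graph over a convex ring. Recently Tkachev [Tk] studied the support functions of the sections as viscosity subsolutions, with Meeks' conjecture as one motivation. We know of no earlier result that determines the topology, or excludes singularities, of an area minimizing hypersurface with a general boundary (1.1) in higher dimensions.

We show, in Theorem 3.3, that a stable $M$ has no singular points, has convex sections, and is diffeomorphic to $S^{n-1}\times[0,1]$. By Theorem 3.5 it is unique and encloses every other minimal hypersurface with the same boundary. Thus the conclusions of Shiffman's theorem and of Meeks' conjecture hold for stable hypersurfaces in all dimensions. We do not determine the topology of unstable hypersurfaces, except in the situation of Corollary 4.4(ii).

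The method comes from the work of Stredulinsky and Ziemer [SZ] on least perimeter sets in a convex container. They bound the mean curvature of the convex hull of a minimizer by forming convex combinations of boundary pieces at the points of contact. They then integrate against the vertical component of the normal to turn the bound into an equality, and finish with the strong maximum principle.

Here the convex hull of $M$ is just that of $\Gamma$, so we take the hull of each section instead. The normals to $M$ at points of contact with a common support plane of a section need not be parallel, and Lemma 3.1 overcomes this. Stability replaces the sign of the vertical component of the normal. To measure the gap between $M$ and the hull we use a sectionwise version of the two-point function of De Philippis and Goldman [DG]. The idea of using such a function in the second variation is theirs.

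Section 4 contains applications. The oriented Plateau problem for $\Gamma$ has at most two solutions, and they are smooth in every dimension. When $\partial K_0$ and $\partial K_1$ are positively curved, $\Gamma$ bounds a smooth connected minimal hypersurface if and only if it bounds one with convex sections; for $n=2$ this goes back to [MW]. Finally, the greatest distance across which two such boundaries can be joined satisfies a Brunn–Minkowski inequality.

## 2. Notation and Preliminaries.

Points of $\mathbf R^{n+1}$ are written $(x,t)$ with $x\in\mathbf R^n$, and $Z=\mathbf R^n\times(0,1)$. The sections of a set $N$ are $N_t=\{x:(x,t)\in N\}$. When $N$ is compact, their support functions are
$$
k_N(p,t)=\max_{x\in N_t}p\cdot x,\qquad p\in\mathbf R^n .
$$
We often split $x=(\xi,z)\in\mathbf R^{n-1}\times\mathbf R$. For a function $g(\xi,t)$ the minimal surface operator is
$$
\mathcal Hg=(1+|Dg|^2)\Delta g-D^2g(Dg,Dg),
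$$
where $D$ and $\Delta$ act in all the variables $(\xi,t)$. At a point where $\nabla_\xi g=0$,
$$
\mathcal Hg=(1+g_t^2)\Delta_\xi g+g_{tt}.\tag{2.1}
$$

**2.1 Definition.** A compact set $N\subset\overline Z$ is a *stationary set* if $N\cap Z$ is nonempty and is the support of a stationary rectifiable $n$-varifold in $Z$.

We use the following maximum principle ([SW], [W, Theorem 1]). If $g$ is smooth, and near a point of $N\cap Z$ lying on the graph of $g$ the set $N$ is contained in $\{z\le g(\xi,t)\}$, then
$$
\mathcal Hg\ge0\quad\text{at that point.}\tag{2.2}
$$
We also use the convex hull property [Si, Theorem 19.2]: a compactly supported varifold that is stationary outside a compact set lies in the convex hull of that set.

**2.2 Lemma.** *If $N$ is a stationary set, then $N_t\ne\emptyset$ for $0\le t\le1$, and $k_N(p,t)$ is convex in $t$. It is upper semicontinuous on $\mathbf R^n\times[0,1]$ and locally Lipschitz on $\mathbf R^n\times(0,1)$.*

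**Proof.** For $0\le a<b\le1$, the part of $N$ between the heights $a$ and $b$ lies in the convex hull of $(N_a\times\{a\})\cup(N_b\times\{b\})$. If some section were empty, this would force $N\cap Z=\emptyset$. The same inclusion gives convexity in $t$. Upper semicontinuity follows from compactness. Finally, $k_N$ is Lipschitz in $p$ uniformly in $t$, and a bounded convex function of $t$ is locally Lipschitz. ∎

**2.3 Definition.** A *spanning hypersurface* for $(K_0,K_1)$ is a stationary set $M$ with $M_i=\partial K_i$, $i=0,1$, that has the following properties.

(i) There is a compact set $\Sigma\subset M\cap Z$ with $H^{n-2}(\Sigma)=0$ such that $M\setminus\Sigma$ is a connected smooth embedded hypersurface with boundary $\Gamma$. It is dense in $M$ and, with multiplicity one, is stationary in $Z$.

(ii) $M\setminus\Sigma$ has a continuous unit normal $\nu=(\bar\nu,\nu_{n+1})$ whose horizontal part $\bar\nu$ points out of $K_i$ along $\partial K_i\times\{i\}$.

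We call $M$ *smooth* if $\Sigma$ can be taken empty, and we put $M^\circ=M\setminus(\Sigma\cup\Gamma)$. The function $t$ is harmonic on $M^\circ$, so Hopf's lemma gives $\bar\nu\ne0$ on $\Gamma$.

Area minimizing hypersurfaces are discussed in Theorem 4.1. The classical case is covered by the next lemma, whose proof is the density argument of [EWW].

**2.4 Lemma.** *A compact connected smoothly immersed minimal hypersurface whose boundary is mapped diffeomorphically onto $\Gamma$ is a smooth spanning hypersurface.*

**Proof.** By the maximum principle its interior lies in $Z$. Suppose $P\in Z$ has $q$ preimages. The field $(X-P)/|X-P|^n$ has nonnegative tangential divergence, so $q\,H^{n-1}(S^{n-1})$ is at most its flux through $\Gamma$. This flux is at most the sum of the areas of the radial projections of the two components of $\Gamma$ to the unit sphere about $P$.

Each projection bounds a convex subset of an open hemisphere. By Crofton's formula its area is less than $H^{n-1}(S^{n-1})$. Hence $q\le1$, and the hypersurface is embedded. Together with $K_0\times\{0\}$ and $K_1\times\{1\}$ it bounds a region, whose outer normal satisfies (ii). ∎

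Let $A$ be the second fundamental form of $M^\circ$, and set
$$
L=\Delta_M+|A|^2,\qquad Q(v,w)=\int_{M^\circ}\nabla v\cdot\nabla w-|A|^2vw,\qquad Q(v)=Q(v,v).
$$
We say that $M$ is *stable* if $Q(v)\ge0$ for all Lipschitz $v$ with compact support in $M^\circ$. A smooth $M$ is *strictly stable* if the first Dirichlet eigenvalue of $-L$ is positive.

A locally Lipschitz function $u$ is a *subsolution* if $Lu\ge0$ in the sense of distributions. By Ishii's theorem [I], this is equivalent to requiring $L\varphi\ge0$ wherever a smooth function $\varphi$ touches $u$ from above.

Consider a point of $M^\circ$, at height $t_0$, where $\bar\nu\ne0$. After a rigid motion of $\mathbf R^n$, $M$ is near this point a graph $z=f(\xi,t)$ with
$$
\nu=\frac{(-\nabla_\xi f,\,1,\,-f_t)}{W},\qquad W=\sqrt{1+|Df|^2},
$$
and the point corresponds to $\xi=0$, with $\nabla_\xi f(0,t_0)=0$. We call these *adapted coordinates* and write
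$$
V=f_t(0,t_0),\qquad m=\Delta_\xi f(0,t_0).
$$
Let $\mathcal L$ be the linearization of $\mathcal H$ at $f$. Then $\mathcal L\sigma=W^3L(\sigma/W)$, and $\mathcal L$ annihilates the components of $\nabla_\xi f$. At $(0,t_0)$ we have
$$
f_{tt}=-(1+V^2)m,\tag{2.3}
$$
$$
\mathcal L\sigma=(1+V^2)\Delta_\xi\sigma+\sigma_{tt}+2Vm\,\sigma_t-2V\,\nabla_\xi f_t\cdot\nabla_\xi\sigma .\tag{2.4}
$$

## 3. Main Results

Throughout this section $M$ is a spanning hypersurface for $(K_0,K_1)$. For a stationary set $N$ we define on $M\setminus\Sigma$
$$
u_N(x,t)=k_N(\bar\nu,t)-\bar\nu\cdot x=\max_{y\in N_t}\ \bar\nu(x,t)\cdot(y-x).\tag{3.1}
$$
By Lemma 2.2, $u_N$ is bounded and upper semicontinuous, and it is locally Lipschitz on $M^\circ$. Clearly $u_M\ge0$. At a point where $\bar\nu\neq0$, $u_M$ vanishes exactly when $\bar\nu$ is an outer normal to the convex hull of the section.

We begin with the counterpart of the curvature estimate for the convex hull in [SZ, Theorem 3.3].

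**3.1 Lemma.** *The function $u_N$ is a subsolution on $\{\bar\nu\ne0\}\cap M^\circ$, and $u_N^+$ is a subsolution on $M^\circ$.*

**Proof.** Take adapted coordinates at a point where $\bar\nu\ne0$. Then $\sigma=Wu_N$ is given by
$$
\sigma(\xi,t)=\max_{(\eta,y)\in N_t}\big[\,y-f(\xi,t)-\nabla_\xi f(\xi,t)\cdot(\eta-\xi)\,\big].
$$
Let a smooth function $\varphi$ touch $\sigma$ from above at $(0,t_0)$, and let $(\eta_0,y_0)\in N_{t_0}$ attain the maximum there. We must show that $\mathcal L\varphi\ge0$ at $(0,t_0)$. Define
$$
G(\xi,\eta,t)=f(\xi,t)+\nabla_\xi f(\xi,t)\cdot(\eta-\xi)+\varphi(\xi,t).
$$
For $(\xi,t)$ near $(0,t_0)$ we have
$$
y\le G(\xi,\eta,t)\quad\text{whenever }(\eta,y)\in N_t,\tag{3.2}
$$
and $y_0=G(0,\eta_0,t_0)$. In what follows all derivatives are evaluated at $(\xi,\eta,t)=(0,\eta_0,t_0)$.

By (3.2), $G(\cdot,\eta_0,t_0)$ has a local minimum at $0$. Therefore $\nabla_\xi G=0$ and $\tau:=\Delta_\xi G\ge0$. Put $U=G_t$ and $\psi=\varphi+\eta_0\cdot\nabla_\xi f$. Since $G(\xi,\eta_0,t)=f-\xi\cdot\nabla_\xi f+\psi$, we find
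$$
\nabla_\xi\psi=0,\qquad \Delta_\xi\psi=\tau+m,\qquad \psi_t=U-V,\qquad \psi_{tt}=G_{tt}-f_{tt}.\tag{3.3}
$$
Now $\mathcal L\varphi=\mathcal L\psi$, so (2.3), (2.4) and (3.3) give
$$
\mathcal L\varphi=(1+V^2)\tau+2(1+UV)m+G_{tt}.\tag{3.4}
$$

Next we use the stationarity of $N$. For $c\in\mathbf R$ let
$$
g_c(\eta,t)=G\big(c(\eta-\eta_0),\eta,t\big).
$$
By (3.2), near $(\eta_0,y_0,t_0)$ the set $N$ lies below the graph of $g_c$, and it touches the graph at that point. The function $G$ is affine in $\eta$, and its matrix of mixed derivatives in $\xi$ and $\eta$ is $D^2_\xi f$. Hence at $(\eta_0,t_0)$
$$
\nabla_\eta g_c=0,\qquad \partial_tg_c=U,\qquad \Delta_\eta g_c=c^2\tau+2cm,\qquad \partial_t^2g_c=G_{tt}.
$$
From (2.1) and (2.2) we obtain
$$
P(c):=(1+U^2)(c^2\tau+2cm)+G_{tt}\ge0\qquad\text{for all }c\in\mathbf R.\tag{3.5}
$$
Choose $c_0=(1+UV)/(1+U^2)$. Since $(1+U^2)(1+V^2)-(1+UV)^2=(U-V)^2$, equation (3.4) becomes
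$$
\mathcal L\varphi=P(c_0)+\frac{(U-V)^2}{1+U^2}\,\tau\ \ge\ 0.\tag{3.6}
$$
This proves the first assertion.

Where $u_N>0$ we have $\bar\nu\ne0$, so the first assertion applies. Where $u_N^+=0$, a smooth function touching $u_N^+$ from above has a local minimum equal to $0$, so $L$ applied to it is nonnegative. This proves the second assertion. ∎

The next lemma takes the place of the flux identity in [SZ].

**3.2 Lemma.** *Suppose $M$ is stable. Let $u\ge0$ be a bounded subsolution on $M^\circ$ that tends to $0$ at $\Gamma$. Then either $u\equiv0$, or $u$ is smooth and positive and $Lu=0$.*

**Proof.** By the monotonicity formula, the area of $M$ in a small ball of radius $r$ centered on $\Sigma$ is at most $Cr^n$. Cover $\Sigma$ by finitely many such balls with $\sum r_i^{n-2}$ small. Taking the minimum of the usual cutoff functions, we obtain Lipschitz functions $0\le\chi_j\le1$ that vanish near $\Sigma$, equal $1$ at distance greater than $1/j$ from $\Sigma$, and satisfy
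$$
\int|\nabla\chi_j|^2\to0 .
$$
Apply stability to the product of $\chi_j$ with a fixed function that vanishes near $\Gamma$ and equals $1$ near $\Sigma$. Since $M$ is smooth near $\Gamma$, Fatou's lemma gives $\int_{M^\circ}|A|^2<\infty$.

For $\varepsilon>0$ let $u_\varepsilon=(u-\varepsilon)^+$ and $w=\chi_ju_\varepsilon$. Then $w$ is Lipschitz with compact support in $M^\circ$. Testing $Lu\ge0$ with $\chi_j^2u_\varepsilon$ gives
$$
Q(w)=Q(u,\chi_j^2u_\varepsilon)+\int u_\varepsilon^2|\nabla\chi_j|^2+\varepsilon\int|A|^2\chi_j^2u_\varepsilon
\le C\int|\nabla\chi_j|^2+C\varepsilon,
$$
with $C$ independent of $j$ and $\varepsilon$. The form $Q$ is nonnegative, so for $\zeta\in C_0^\infty(M^\circ)$
$$
\Big(\int w\,L\zeta\Big)^2=Q(w,\zeta)^2\le Q(w)\,Q(\zeta).
$$
Letting $j\to\infty$ and then $\varepsilon\to0$ yields $\int u\,L\zeta=0$. Thus $u$ is smooth and $Lu=0$. As $\Delta_Mu\le0$ and $M^\circ$ is connected, the strong maximum principle completes the proof. ∎

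**3.3 Theorem.** *Let $M$ be a stable spanning hypersurface. Then $M$ is smooth, it is real analytic in $Z$, and $\bar\nu$ does not vanish. Each section $M_t$ is the boundary of a convex body $C_t$ with outer normal $\bar\nu/|\bar\nu|$, and $C_t$ is strictly convex for $0<t<1$. In particular $M$ is diffeomorphic to $S^{n-1}\times[0,1]$.*

**Proof.** Let $C_t$ denote the convex hull of $M_t$.

We first show that $u_M\equiv0$. On $\Gamma$ we have $u_M=0$, because the $K_i$ are convex and $\bar\nu$ is an outer normal. By upper semicontinuity $u_M$ tends to $0$ at $\Gamma$. In view of Lemmas 3.1 and 3.2, it suffices to find one zero of $u_M$ in $M^\circ$.

Fix an interior point $o$ of $K_0$. For small $t>0$ the section $M_t$ is a smooth compact hypersurface of $\mathbf R^n$ on which $\bar\nu\cdot(x-o)>0$. At a point $x\in M_t$ farthest from $o$, the vector $\bar\nu$ is therefore a positive multiple of $x-o$, and $u_M(x,t)=0$. Hence $u_M\equiv0$.

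Next we show that $\bar\nu\ne0$ on $M^\circ$. At a point where $\bar\nu\ne0$, take adapted coordinates and let $\theta=\bar\nu/|\bar\nu|$. Then $k_M(\theta,t)\ge f(0,t)$ for $t$ near $t_0$, with equality at $t_0$ because $u_M=0$. Thus
$$
V\ \text{ is a subgradient of the convex function }k_M(\theta,\cdot)\text{ at }t_0.\tag{3.7}
$$
It follows that $|\bar\nu|=(1+V^2)^{-1/2}$ is bounded away from $0$ as long as $t_0$ stays in a compact subinterval of $(0,1)$. So the nonempty open set $\{\bar\nu\ne0\}$ is also closed in $M^\circ$, and it equals $M^\circ$. Consequently every $(x,t)\in M^\circ$ satisfies $x\in\partial C_t$.

We now remove the singular set. Let $(0,a)$, $a\le1$, be the largest interval on which $C_t$ has interior points. We have $a>0$, since $M_t$ is a smooth compact hypersurface for small $t$. By Lemma 2.2, $C_t$ is locally Lipschitz in $t$ for the Hausdorff distance. Therefore
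$$
B=\bigcup_{0<t<a}\partial C_t\times\{t\}
$$
is a connected hypersurface, closed in $\mathbf R^n\times(0,a)$, which is locally a Lipschitz graph in a horizontal direction.

By density, $B$ contains $M\cap\{0<t<a\}$. The nonempty set $M^\circ\cap B$ is open in $B$ by invariance of domain, and it is closed in $B\setminus\Sigma$. Since $H^{n-1}(\Sigma)=0$, the set $B\setminus\Sigma$ is connected and dense in $B$. Hence $B=M\cap\{0<t<a\}$.

The Lipschitz functions that represent $B$ solve the minimal surface equation outside a closed set of $H^{n-1}$ measure zero. They are therefore weak solutions, and so are real analytic (see [GT], [Si]). Thus $M$ is analytic in $\{0<t<a\}$, and $\bar\nu\ne0$ there.

It remains to show that $a=1$. Suppose $a<1$, so that $C_a$ has empty interior. Since $t$ is harmonic on $M$, the flux $\int_{M_t}|\nabla t|\,dH^{n-1}$ is a positive constant for $0<t<a$. As $|\nabla t|\le1$, the surface area of $C_t$ is bounded below. Surface area is continuous on compact convex sets, so $C_a$ has dimension exactly $n-1$.

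Every point of $C_a$ is a limit of points of $\partial C_t$ as $t\uparrow a$, so $C_a\subset M_a$. Since $H^{n-1}(\Sigma)=0$, there is a relative interior point $x_0$ of $C_a$ with $(x_0,a)\in M^\circ$. Near this point $M$ is a graph in the horizontal direction $\theta$ normal to $C_a$.

On the other hand, for $t<a$ close to $a$, the projection of $x_0$ along $\theta$ is interior to the projection of $C_t$. The line $x_0+\mathbf R\theta$ therefore meets $\partial C_t=M_t$ in two distinct points, and both tend to $x_0$ as $t\uparrow a$. This contradicts the graph property, so $a=1$.

Finally, a compact analytic hypersurface contains no line segment, which gives strict convexity. Since $t$ has no critical points on $M$, $M$ is diffeomorphic to $\partial K_0\times[0,1]$. ∎

To compare $M$ with other minimal hypersurfaces, we need the case of equality in Lemma 3.1.

**3.4 Lemma.** *Let $M$ be stable and let $N$ be a stationary set. If $Lu_N=0$ on $M^\circ$, then $k_N(p,t)-k_M(p,t)$ does not depend on $t\in(0,1)$.*

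**Proof.** By elliptic regularity $u_N$ is smooth. By Theorem 3.3, $(\bar\nu/|\bar\nu|,t)$ is a smooth map of $M^\circ$ onto $S^{n-1}\times(0,1)$. Let $(\theta,t_0)$ be a regular value and take adapted coordinates at a preimage. Then $D_\xi^2f$ is negative definite there, so $m\ne0$.

We repeat the proof of Lemma 3.1 with $\varphi=\sigma$. The polynomial $P$ in (3.5) is nonnegative and has a nonzero linear term, so $\tau>0$. Since $\mathcal L\varphi=0$, (3.6) forces $U=V$. By (3.3), the full gradient of $\psi$ vanishes at $(0,t_0)$.

Let $\xi(t)$ be the smooth curve with $\xi(t_0)=0$ and $\nabla_\xi f(\xi(t),t)=0$. Along it,
$$
\psi(\xi(t),t)=\sigma(\xi(t),t)=k_N(\theta,t)-k_M(\theta,t).
$$
Hence $\partial_t(k_N-k_M)=0$ at $(\theta,t_0)$. By Sard's theorem this holds almost everywhere, and $k_N-k_M$ is locally Lipschitz. ∎

In the next theorem, sums of sets are Minkowski sums.

**3.5 Theorem.** *Let $M$ be a stable spanning hypersurface for $(K_0,K_1)$, with sections $\partial C_t$. Let $N^1,\dots,N^q$ be stationary sets, and let $\lambda_j>0$ with $\sum\lambda_j=1$. If*
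$$
\sum_j\lambda_jN^j_t\subset C_t\tag{3.8}
$$
*holds for $t=0$ and $t=1$, then it holds for all $t\in[0,1]$.*

*In particular, $M$ encloses every stationary set $N$ with $N_i\subset K_i$, $i=0,1$, and $M$ is the only stable spanning hypersurface for $(K_0,K_1)$.*

**Proof.** Let $k=\sum\lambda_jk_{N^j}$. With $\theta=\bar\nu/|\bar\nu|$, set
$$
u=\sum_j\lambda_ju_{N^j}=|\bar\nu|\,(k-k_M)(\theta,t).
$$
Since $\bar\nu\ne0$, each $u_{N^j}$ is a subsolution on $M^\circ$. Hence so are $u$ and $u^+$. By hypothesis and upper semicontinuity, $u^+$ tends to $0$ at $\Gamma$.

Suppose $u^+\not\equiv0$. By Lemma 3.2, $u>0$ and $Lu=0$. The distributions $Lu_{N^j}$ are nonnegative, so each of them vanishes. By Lemma 3.4, the positive function $(k-k_M)(\theta,t)$ does not depend on $t$. But its upper limit as $t\to0$ is at most $0$, a contradiction.

Thus $u\le0$. Since $(\theta,t)$ takes every value in $S^{n-1}\times(0,1)$, we have $k\le k_M$, which is (3.8). Two stable spanning hypersurfaces enclose each other, and so by Theorem 3.3 they have the same sections. ∎

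## 4. Plateau's Problem and the Greatest Distance

We first apply the preceding results to area minimizers. Let $T_0$ be the current formed by $K_0\times\{0\}$ and $K_1\times\{1\}$ with opposite orientations, so that $\partial T_0$ is $\Gamma$ oriented as the boundary of a tube.

We need two regularity theorems for a mass minimizing integral $n$-current in $\mathbf R^{n+1}$ with smooth embedded boundary of multiplicity one. Its interior singular set has dimension at most $n-7$ [Si, §37]. By Hardt and Simon [HS], near each boundary point either it is a smooth hypersurface with boundary, of multiplicity one, or its support is a smooth hypersurface passing through the boundary.

**4.1 Theorem.** *Let $T$ minimize mass among integral currents with boundary $\partial T_0$. Then either $T=T_0$, or $T$ is the stable spanning hypersurface for $(K_0,K_1)$ with multiplicity one. Thus there are at most two minimizers, and they have no singular points in any dimension.*

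**Proof.** The support of $T$ lies in the convex hull of $\Gamma$. At each point of $\Gamma$ this hull is contained in a wedge of opening less than $\pi$, which excludes the second alternative of Hardt and Simon. So the singular set $\Sigma$ is compact and disjoint from $\Gamma$, and $H^{n-2}(\Sigma)=0$.

Cutting off near $\Sigma$, we see that each component of $\operatorname{spt}T\setminus\Sigma$ is stationary away from $\Gamma$. It therefore lies in the convex hull of the components of $\Gamma$ that it contains, and it must contain at least one. If the two components of $\Gamma$ lie in different components of $\operatorname{spt}T\setminus\Sigma$, both of these are flat and $T=T_0$.

Otherwise $\operatorname{spt}T\setminus\Sigma$ is connected and has multiplicity one. By the strong maximum principle [SW], $\operatorname{spt}T\setminus\Gamma\subset Z$. The orientation of $T$ provides a normal satisfying Definition 2.3(ii). Thus $\operatorname{spt}T$ is a stable spanning hypersurface, and Theorems 3.3 and 3.5 apply. ∎

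We now turn to hypersurfaces that need not be stable. Let $N$ be a smooth spanning hypersurface. Near $t=0$ and $t=1$ its sections move smoothly with $t$, so $k_N$ is Lipschitz on $S^{n-1}\times[0,1]$.

A path in $N$ from one end to the other can be pushed into the open region that $N$ encloses. This region therefore meets every hyperplane of height $t\in(0,1)$, and the convex hull of each $N_t$ has interior points. By continuity, these hulls all contain balls of a fixed positive radius.

**4.2 Lemma.** *Let $N^1,\dots,N^q$ be smooth spanning hypersurfaces for pairs $(K_0^j,K_1^j)$. Let $\lambda_j>0$, $\sum\lambda_j=1$, and suppose $K_i=\sum\lambda_jK_i^j$ for $i=0,1$. If $M$ is a stable spanning hypersurface for $(K_0,K_1)$ that is not strictly stable, then each $k_{N^j}-k_M$ is independent of $t$.*

**Proof.** There is a function $\omega$, positive in $M^\circ$ and zero on $\Gamma$, with $L\omega=0$. The subsolution $u=\sum\lambda_ju_{N^j}$ is Lipschitz on $M$ and vanishes on $\Gamma$. Hence $Q(u,\omega)=0$, and $Q(u,v)\le0$ for every nonnegative $v\in H_0^1(M)$.

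Given $0\le\zeta\in C_0^\infty(M^\circ)$, take $v=\zeta$ and then $v=\omega-\varepsilon\zeta$ with $\varepsilon$ small. This gives $Q(u,\zeta)=0$. So $Lu=0$, each $Lu_{N^j}$ vanishes, and Lemma 3.4 applies. ∎

**4.3 Theorem.** *Let $N^1,\dots,N^q$ be smooth spanning hypersurfaces, stable or not, for pairs $(K_0^j,K_1^j)$ with positively curved boundaries. Let $\lambda_j>0$, $\sum\lambda_j=1$, and $K_i=\sum\lambda_jK_i^j$. Then $(K_0,K_1)$ has a stable spanning hypersurface.*

The case $q=1$ says that a boundary which bounds any smooth connected minimal hypersurface also bounds a stable one with convex sections.

**Proof.** We deform a catenoid. Let $r(t)$ solve
$$
rr''=(n-1)(1+r'^2),\qquad r(\tfrac12)=\rho,\qquad r'(\tfrac12)=0 .
$$
For large $\rho$ the solution exists on $[0,1]$, and $N^0=\{|x|=r(t)\}$ is a minimal hypersurface on which $r'$ and $|A|$ are $O(1/\rho)$. By the Poincaré inequality in $t$ it is strictly stable. The quantity $r(0)+r(1)-2r(\frac12)$ is positive and tends to $0$ as $\rho\to\infty$. We may therefore choose $\rho$ so that
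$$
k_{N^0}-k_{N^1}\ \text{ is not independent of }t.\tag{4.1}
$$

For $0\le s\le1$ let
$$
k^s=(1-s)k_{N^0}+s\sum_{j\ge1}\lambda_jk_{N^j},
$$
and let $K_i(s)$ be the convex body with support function $k^s(\cdot,i)$. These bodies have smooth positively curved boundaries that depend smoothly on $s$. Let $I$ be the set of $s$ for which $(K_0(s),K_1(s))$ has a stable spanning hypersurface $M^s$. Then $0\in I$.

Let $s\in I$ with $s<1$. Then $M^s$ is strictly stable. This is known for $s=0$, and for $s>0$ it follows from Lemma 4.2 and (4.1). The Dirichlet problem for $L$ is therefore uniquely solvable. By the implicit function theorem, all nearby boundaries bound nearby strictly stable minimal hypersurfaces. So $I$ contains a neighborhood of $s$ in $[0,1]$.

To see that $I$ is closed, note that by Theorem 3.5
$$
k_{M^s}\ge k^s,\qquad\text{with equality at }t=0,1.
$$
Since $k_{M^s}$ is convex in $t$, its Lipschitz constant in $t$ is at most that of $k^s$, which is bounded independently of $s$. By (3.7), the slope $V$ is uniformly bounded on $M^s$. The same inequality shows that the sections of $M^s$ enclose balls of a fixed radius, and they all lie in a fixed ball.

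It follows that $M^s$ is covered by graphs in horizontal directions, over balls and half balls of a fixed size, with uniformly bounded gradients. On the flat faces of the half balls the boundary values are uniformly smooth. The interior and boundary Hölder gradient estimates and the Schauder estimates [GT, Chapters 13 and 6] now bound all derivatives. Hence any sequence of the $M^s$ has a subsequence converging smoothly, up to the boundary, to a stable spanning hypersurface.

Thus $I$ is closed, and $I=[0,1]$. ∎

Suppose $K_0$ and $K_1$ have smooth positively curved boundaries. Let $d(K_0,K_1)$ be the supremum of those $\ell>0$ for which
$$
(\partial K_0\times\{0\})\cup(\partial K_1\times\{\ell\})
$$
bounds a smooth compact connected minimal hypersurface. It is defined whenever there is such an $\ell$.

**4.4 Corollary.** *(i) If $d(K_0,K_1)$ and $d(K_0',K_1')$ are defined, then*
$$
d(K_0+K_0',\,K_1+K_1')\ \ge\ d(K_0,K_1)+d(K_0',K_1').
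$$
*(ii) At the distance $\ell=d(K_0,K_1)$ the boundary bounds at most one smooth compact connected minimal hypersurface. If there is one, it is stable and has convex sections.*

**Proof.** (i) Suppose the two pairs can be joined at distances $\ell$ and $\ell'$. Rescale both hypersurfaces to height $1$, and apply Theorem 4.3 with weights $\ell/(\ell+\ell')$ and $\ell'/(\ell+\ell')$. The bodies $(K_i+K_i')/(\ell+\ell')$ can then be joined at distance $1$. Hence the bodies $K_i+K_i'$ can be joined at distance $\ell+\ell'$.

(ii) We may assume $\ell=1$. Let $N$ be such a hypersurface, and let $M$ be the stable one given by Theorem 4.3. If $M$ were strictly stable, the implicit function theorem would give a solution at a greater distance. So Lemma 4.2 applies, and $k_N-k_M$ is independent of $t$. It vanishes at $t=0$, and therefore $N_t$ has convex hull $C_t$ for every $t$.

For $0<t<1$ every point of $\partial C_t$ is an extreme point of $C_t$, and so belongs to $N_t$. Thus $M\subset N$. Since $M$ is open and closed in the connected manifold $N$, we conclude that $N=M$. ∎
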